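\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\euc}{\mathrm{euc}}
\newcommand{\av}{\operatorname*{avg}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}

\begin{document}
\title[Zoll families of free boundary minimal disks]{Zoll families of free boundary minimal disks and a Gauss lemma for minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the small deformations of the round $(n+1)$-ball that carry an $\RP^n$-family of free boundary minimal disks. For every metric close to the Euclidean one, the domains with such a family of given area form an infinite-dimensional manifold, with a geometric chart onto an open set of odd functions on $S^n$. Near the round ball this answers a question of Haslhofer and Ketover. It produces nonround convex bodies in $\R^{n+1}$ with a free boundary minimal disk in every direction. It also shows that every point of every Riemannian manifold is the center of canonical small balls for which the Gauss lemma holds with minimal hypersurfaces in place of geodesics. The same method classifies the metrics near the round sphere with a Zoll family of minimal hyperspheres.
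\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our starting point is the description of the minimal disks in the round ball.

\begin{theorem}[equatorial disks \cite{Nitsche}]\label{thm_nitsche}
Every immersed free boundary minimal disk in the unit ball of $\R^3$ is equatorial. In particular, these disks form a family parametrized by $\RP^2$.
\end{theorem}

When the ball is deformed, Lusternik--Schnirelmann theory on $\RP^2$ predicts that at least three disks survive. For strictly convex 3-balls with nonnegative Ricci curvature, the first embedded disk is due to Gr\"uter--Jost \cite{GJ}, and Jost \cite{Jost} treated domains close to the round ball. Haslhofer--Ketover \cite{HK} found two disks in general and three for generic metrics. The prediction has now been confirmed in full by Sarnataro--Stryker--Wang--Zhou \cite{SSWZ}, building on \cite{WZ}. The opposite extreme, where all the disks survive, was raised as a problem in \cite{HK}.

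\begin{question}[{families \cite[Remark 2.10]{HK}}]\label{question}
Which deformations of the round 3-ball still carry an $\RP^2$-family of embedded free boundary minimal disks?
\end{question}

For chords in place of disks the answer is classical. A convex body has a double normal in every direction exactly when it has constant width, that is, when its support function is a constant plus an odd function. For closed geodesics on $S^2$ the question goes back to Zoll \cite{Zoll}. Guillemin \cite{Guillemin} showed that every odd function is tangent to a Zoll deformation of the round metric, and LeBrun--Mason \cite{LM} described Zoll surfaces by twistor methods. Ambrozio--Marques--Neves \cite{AMN} extended Guillemin's theorem to minimal hyperspheres in $S^n$, and Ambrozio--Guajardo \cite{AG} gave further constructions; see \cite{AMN2,Martins} for the relation to min-max widths. These constructions for minimal hyperspheres do not parametrize all nearby solutions. In the free boundary setting we know of no earlier example of a nonround convex body with such a family.\\

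In this paper we answer Question \ref{question} for all small deformations, in all dimensions. Let $n\geq2$, let $B\subset\R^{n+1}$ be the closed unit ball, let $S=\partial B$, and let $D$ be the closed unit $n$-disk. A \emph{deformation} is a pair $(g,\rho)$, where $g$ is a smooth metric on the closed ball of radius $2$, and $\rho\in C^\infty(S)$ defines the domain
\[
K_\rho=\{rx\,:\,x\in S,\ 0\leq r\leq 1+\rho(x)\}.
\]
Neighborhoods and smallness refer to the $C^\infty$ topology. We call an embedded $n$-disk \emph{almost equatorial} if it is $C^{2,\alpha}$-close to an equatorial disk; see Section \ref{sec_red}. We call $(K_\rho,g)$ \emph{Zoll} if there is a continuous injective map from $\RP^n$ to its almost equatorial free boundary minimal disks.

\begin{theorem}[classification]\label{thm_main}
There is a neighborhood $\mathcal U$ of $(g_\euc,0)$ with the following properties. Each $(g,\rho)\in\mathcal U$ determines a smooth family of properly embedded minimal disks $\Sigma_v=\Sigma_{-v}\subset (K_\rho,g)$, $v\in S$. Let $a(v)$ be the area of $\Sigma_v$, and let $b(v)v$ be the point where $\Sigma_v$ meets the line $\R v$. Then:
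\begin{enumerate}
\item The almost equatorial free boundary minimal disks are exactly the $\Sigma_v$ with $da(v)=0$. The domain is Zoll if and only if $a$ is constant. In that case each hyperplane in each tangent space of $\partial K_\rho$ is tangent to the boundary of exactly one of these disks.
\item The map $(g,\rho)\mapsto(g,a,b)$ is a diffeomorphism from $\mathcal U$ onto a neighborhood of $(g_\euc,|D|,0)$ in
\[
\{\text{metrics}\}\times C^\infty_{\mathrm{even}}(S)\times C^\infty_{\mathrm{odd}}(S).
\]
\end{enumerate}
In particular, for every $g$ near $g_\euc$, every $A$ near $|D|$ and every small odd function $b$, there is exactly one $\rho$ with $(g,\rho)\in\mathcal U$ such that $(K_\rho,g)$ is Zoll with area $A$ and offset function $b$.
\end{theorem}

So the metric imposes no obstruction, and the solutions have the same freedom as bodies of constant width. In Euclidean space we obtain the following.

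\begin{corollary}[convex bodies]\label{cor_bodies}
For every odd $f\in C^\infty(S)$ there is a smooth curve $\rho_t=tf+O(t^2)$ such that $K_{\rho_t}\subset\R^{n+1}$ is a strictly convex Zoll body whose disks have area $|D|$. If $f$ is not linear, these bodies are not balls for small $t\neq0$. On the other hand, a Zoll body $K_\rho\subset\R^{n+1}$ with $\rho$ small is a ball if it is symmetric about the origin, or if all its disks pass through the origin.
\end{corollary}

In the setting of Question \ref{question} the restriction to almost equatorial disks is automatic.

\begin{corollary}[three-balls]\label{cor_three}
Let $n=2$, and let $(g,\rho)$ be a small deformation with $\Ric_g\geq0$ on $K_\rho$. Then $(K_\rho,g)$ carries an $\RP^2$-family of embedded free boundary minimal disks if and only if $a$ is constant. Moreover, for every $\varphi\in C^\infty(\RP^2)$ there is a strictly convex body in $\R^3$ whose embedded free boundary minimal disks correspond bijectively to the critical points of $\varphi$. In particular, every integer $k\geq3$ occurs as the exact number of such disks.
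\end{corollary}

Next, recall the Gauss lemma: the geodesics through a point $p$ meet each small geodesic sphere about $p$ orthogonally, and its diameters all have the same length. This statement has an exact counterpart for minimal hypersurfaces in an arbitrary metric.

\begin{theorem}[Gauss lemma]\label{thm_gauss}
Let $p$ be any point of any Riemannian manifold $(M^{n+1},g)$, and identify $T_pM$ with $\R^{n+1}$. For small $r>0$ there are strictly convex domains $K(p,r)=\exp_p(rK_{\rho_r})$, whose boundaries foliate a punctured neighborhood of $p$, with the following property. Every hyperplane in $T_pM$ is tangent at $p$ to an embedded free boundary minimal disk in $K(p,r)$ of area exactly $|D|r^n$.

The function $\rho_r$ is the only small function for which the rescaled domain is Zoll of area $|D|$ with all its disks passing through $p$. It satisfies
\begin{equation}\label{eq_exp}
\rho_r(x)=\frac{r^2}{6(n+2)}\Big(2\Ric_p(x,x)-\frac1n\Sc(p)\Big)+O(r^3).
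\end{equation}
\end{theorem}

No condition on $p$ is needed. By contrast, foliations by small constant mean curvature spheres can only be centered at critical points of the scalar curvature \cite{Ye}. The phenomenon is special to curves and hypersurfaces: in Proposition \ref{prop_weyl} (intermediate dimensions) we show that for $k$-disks with $2\leq k\leq n-1$ it forces the Weyl tensor to vanish at $p$.

Finally, our method turns the existence theorem of \cite{AMN} into a classification. We call a metric on $S^n$ Zoll if it carries an $\RP^n$-family of almost equatorial minimal hyperspheres.

\begin{theorem}[spheres]\label{thm_spheres}
To every metric $g$ near the round metric of $S^n$ and every small $\rho\in C^\infty(S^n)$ one can assign an even function $a$ and an odd function $b$ such that $(g,\rho)\mapsto(g,a,b)$ is a diffeomorphism between neighborhoods, and $e^{2\rho}g$ is Zoll if and only if $a$ is constant. The constant is then the area of the hyperspheres. Thus, in every conformal class near the round one, the nearly round Zoll metrics with given area are parametrized by the small odd functions.
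\end{theorem}

All these results are local. We do not classify Zoll balls far from the round one.\\

Let us outline the proof of Theorem \ref{thm_main} (classification). Following the scheme of \cite{Guillemin,AMN}, we first reduce to a function $a$ on $\RP^n$, and then try to make $a$ constant by the Nash--Moser theorem. The derivative of $a$ with respect to $\rho$ is a weighted Funk transform $R$ over the boundaries $\partial\Sigma_v$. As in \cite{AMN}, the operator $RR^*$ is invertible, which gives a right inverse of $R$ and hence existence. To classify the solutions one must also control the kernel of $R$. This kernel is infinite-dimensional and moves with $\rho$.

We do this by adjoining the offset $b$. At the round ball, $a$ detects the even part of $\rho$ and $b$ detects the odd part, much as half-sections determine a star body \cite{Groemer}. The main point is that the combined linearization $T$ remains \emph{injective} after perturbation. A Neumann series does not apply, because moving the domains of integration costs a derivative. However, products of the form $R_cR_{c'}^*$, with arbitrary weights $c,c'$, do vary continuously in operator norm. Applying this to a Schur complement, we show that every localized Funk transform is small on $\ker T$. Each localized transform agrees with the transform of a centrally symmetric family, which is invertible. It follows that $\ker T=0$.

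\section{The implicit function argument}

Throughout this section, $G=O(n+1)$, $m=(n-1)/2$, $\alpha=1/2$, and $\Lambda=(1-\Delta_S)^{1/2}$. We denote by $X_i$ the standard rotation fields on $S$, so that $\sum_iX_i\otimes X_i$ is the round metric. All perturbations are assumed to be as small as needed.

\subsection{Tame maps}
We use the language of Hamilton \cite{Hamilton}, and write \emph{tame} for smooth tame. The Nash--Moser theorem \cite[III.1.1.1]{Hamilton} states the following. Let $\mathcal P$ be a tame map between tame Fr\'echet spaces, whose derivative is bijective at every point of an open set and has a tame family of inverses. Then $\mathcal P$ is locally invertible there, with tame local inverse. We also use four standard facts.

\smallskip
(T1) On compact manifolds, nonlinear differential operators, composition, inversion of diffeomorphisms and integration along fibers are tame \cite[II.2]{Hamilton}. If the inverses of a tame family of linear maps are continuous and satisfy tame estimates, then they form a tame family \cite[II.3.1.1]{Hamilton}.

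(T2) For a Banach space $\X$, grade $C^\infty(G;\X)$ by the $C^k$ norms. Bounded bilinear maps induce tame maps between such spaces. Inversion is tame on a $C^0$-neighborhood of a constant isomorphism in $C^\infty(G;\mathcal L(\X,\Y))$. Both assertions follow from the Leibniz rule and interpolation between $C^k$ norms.

(T3) For a distribution $h$ on a round sphere, the $C^k$ norm of the orbit map $Q\mapsto h\circ Q\in H^s$ on the orthogonal group is equivalent to $\|h\|_{H^{s+k}}$.

(T4) Let $q\leq2$, and let $e_1,\dots,e_q$ be orthonormal vectors depending on a parameter in a closed manifold. Let $f=(f_1,\dots,f_q)$ and $h$ be functions of $x\in S$ and of the parameter, with $f_i$ close to $x\cdot e_i$. Then $\int_S\delta(f)h\,dx$ is tame in $(f,h)$. Indeed, normalizing $x+\sum_i(f_i-x\cdot e_i)e_i$ defines a diffeomorphism of $S$ that maps $\{f=0\}$ to a fixed great sphere, so (T1) applies.

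\subsection{The reduced family}\label{sec_red}
Fix a smooth function $\beta$ on $[0,1]$ with $\beta=0$ on $[0,\frac13]$ and $\beta=1$ on $[\frac23,1]$. The map
\[
\psi_\rho(z)=\big(1+\beta(|z|)\rho(z/|z|)\big)z
\]
is a diffeomorphism $B\to K_\rho$. It preserves rays and is the identity near $0$. We use it to identify $(K_\rho,g)$ with $(B,\gamma)$, where $\gamma=\psi_\rho^*g$ depends tamely on $(g,\rho)$.

Set $F(y,t)=(\sqrt{1-t^2}\,y,t)$ for $y\in D$ and $|t|<1$. For $Q\in G$ and small $u\in C^{2,\alpha}(D)$, let
\[
\Sigma(Q,u)=\{QF(y,u(y)):y\in D\}.
\]
This is a properly embedded disk in $B$. The \emph{almost equatorial} disks are those with $\|u\|_{C^{2,\alpha}}<\eps_0$, where $\eps_0=\eps_0(n)$ is fixed in Lemma \ref{lem_crit} below. The first variation of the $\gamma$-area has the form
\begin{equation}\label{eq_first}
\frac{d}{ds}\Big|_{s=0}|\Sigma(Q,u+s\phi)|_\gamma=\int_DH\phi+\int_{\partial D}\Theta\phi .
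\end{equation}
Here $H$ depends on the 2-jet of $u$ and the 1-jet of $\gamma$, and $\Theta$ depends on the 1-jet of $u$ and the value of $\gamma$. The disk is minimal if and only if $H=0$, and it meets $S$ orthogonally if and only if $\Theta=0$. We consider the following system for $u$ and $\lambda\in\R^n$:
\begin{equation}\label{eq_sys}
H=0\ \text{ in }D,\qquad \Theta-\lambda\cdot y=0\ \text{ on }\partial D,\qquad \int_{\partial D}u\,y=0 .
\end{equation}
Put $\X=C^{2,\alpha}(D)\times\R^n$ and $\Y=C^\alpha(D)\times C^{1,\alpha}(\partial D)\times\R^n$.

\begin{proposition}[reduced family]\label{prop_red}
There is $\eps_1=\eps_1(n)>0$ such that, for $\gamma$ near $g_\euc$ and every $Q$, the system \eqref{eq_sys} has exactly one solution $(u_Q,\lambda_Q)$ of $\X$-norm less than $\eps_1$. As an element of $C^\infty(G\times D)\times C^\infty(G;\R^n)$ it depends tamely on $\gamma$, and it vanishes for $\gamma=g_\euc$.
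\end{proposition}

\begin{proof}
At $\gamma=g_\euc$ and $(u,\lambda)=0$, the linearization of \eqref{eq_sys} is
\[
L_0(u,\lambda)=\Big(-\Delta u,\ \partial_ru-u-\lambda\cdot y,\ \int_{\partial D}u\,y\Big).
\]
The Steklov eigenfunctions of $D$ with eigenvalue $1$ are the linear functions, so $L_0:\X\to\Y$ is an isomorphism. The left hand side of \eqref{eq_sys} is a $C^1$ function of $(\gamma,u,\lambda)\in C^4\times\X$. Hence the usual implicit function theorem gives existence and uniqueness.

For tameness, we apply the Nash--Moser theorem to the map that sends $(\gamma,u,\lambda)$, with $u\in C^\infty(G\times D)$ and $\lambda\in C^\infty(G;\R^n)$, to $\gamma$ together with the left hand side of \eqref{eq_sys}. This map is tame by (T1). Its derivative in $(u,\lambda)$ is a family $L(Q)$ of oblique derivative problems close to $L_0$, whose coefficients $c$ are tame in $(\gamma,u)$. For $w=L^{-1}h$ we have
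\[
\sup_Q\|w(Q)\|_{C^k(D)}+\|w\|_{C^k(G;\X)}\leq C_k\big(\|h\|_{C^{k+2}}+\|c\|_{C^{k+2}}\|h\|_{C^2}\big).
\]
The first term is bounded by the Schauder estimates for fixed $Q$, with their usual tame dependence on the coefficients. The second is bounded by (T2). Since
\[
H^k(G\times D)=L^2(G;H^k(D))\cap H^k(G;L^2(D)),
\]
Sobolev embedding gives tame estimates for all mixed derivatives as well. Continuity of the inverses follows from these estimates and the identity $L^{-1}-\tilde L^{-1}=L^{-1}(\tilde L-L)\tilde L^{-1}$. By (T1) the inverses form a tame family, and the Nash--Moser theorem applies.
\end{proof}

If $O=\mathrm{diag}(O',\pm1)\in G$, then uniqueness gives $u_{QO}=\pm u_Q\circ O'$. Hence $\Sigma_v:=\Sigma(Q,u_Q)$ depends only on $\pm v$, where $v=Qe_{n+1}$. The function $U(y,v):=u_Q(Q^{-1}y)$ is well defined for $y\in B\cap v^\perp$, and is odd in $v$. We set
\[
a(v)=|\Sigma_v|_\gamma,\qquad b(v)=U(0,v).
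\]
Then $a$ is even, $b$ is odd, both are tame in $(g,\rho)$, and $\Sigma_v\cap\R v=\{b(v)v\}$.

Fix an even cutoff $\chi$, supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$. Let $\pi(x,v)$ be the normalized projection of $x$ to $v^\perp$. On $S\times S$ we define
\begin{equation}\label{eq_Phi}
\Phi(x,v)=x\cdot v-\chi(x\cdot v)\,U(\pi(x,v),v).
\end{equation}
This function is odd in $v$ and close to $\Phi_0=x\cdot v$. The zero set of $\Phi(\cdot,v)$ is $\Gamma_v:=\partial\Sigma_v$. For a unit vector $e\perp v$ and $\theta\in\R/2\pi\mathbb Z$, we put
\begin{equation}\label{eq_Psi}
w=\cos\theta\,v+\sin\theta\,e,\qquad \Psi(x,v,e,\theta)=\frac{\Phi(x,w)-\cos\theta\,\Phi(x,v)}{\sin\theta}.
\end{equation}
Since $\Phi$ is odd in $v$, the numerator vanishes at $\theta=0$ and $\theta=\pi$. Thus $\Psi$ is smooth, tame in $\Phi$, and close to $x\cdot e$.

\begin{lemma}[critical points]\label{lem_crit}
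The map $\pm v\mapsto\Sigma_v$ is injective. The almost equatorial free boundary minimal disks are exactly the $\Sigma_v$ with $da(v)=0$.
\end{lemma}

\begin{proof}
On $\Gamma_v$ we have $\Phi(\cdot,w)=\sin\theta\,\Psi$. This does not vanish identically unless $w=\pm v$, which proves injectivity.

Now move $v$ with velocity $e\in v^\perp$, and write the moving disks as $\Sigma(Q,\tilde u_s)$ with $Q$ fixed. We identify $v^\perp$ with $\R^n$ by $Q$. Differentiating $\Phi=0$ along the boundary gives
\[
\partial_s\tilde u_s|_{s=0}=-d_v\Phi(e)=-y\cdot e+O(\|U\|_{C^1}|e|)\quad\text{on }\partial D.
\]
By \eqref{eq_first} and \eqref{eq_sys},
\[
da(v)e=-\int_{\partial D}(\lambda_Q\cdot y)\big(y\cdot e+O(\|U\|_{C^1}|e|)\big).
\]
Taking $e=\lambda_Q$, we see that $da(v)=0$ if and only if $\lambda_Q=0$. This holds exactly when $\Sigma_v$ meets $S$ orthogonally.

Finally, let $\Sigma(Q,u)$ be a free boundary minimal disk with $\|u\|_{C^{2,\alpha}}<\eps_0$. For small $\xi\in\R^n$, let $Q_\xi$ be $Q$ followed by the rotation that tilts $v$ by $\xi$, and write the same disk as $\Sigma(Q_\xi,u_\xi)$. Then
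\[
\int_{\partial D}u_\xi\,y=-|D|\,\xi+O(\eps_0+|\xi|^2).
\]
By Brouwer's theorem this vanishes for some $|\xi|\leq C\eps_0$. For this $\xi$, the pair $(u_\xi,0)$ solves \eqref{eq_sys} and has norm at most $C'\eps_0$. We fix $\eps_0$ so small that $C'\eps_0<\eps_1$. Then the disk is one of the $\Sigma_v$, by uniqueness.
\end{proof}

\subsection{Linearization}
For an amplitude $c\in C^\infty(S\times S)$ we define
\[
R_cf(v)=\int_S\delta(\Phi(x,v))\,c(x,v)f(x)\,dx .
\]
By (T4), this is tame in $(\Phi,c,f)$, and so is the $L^2$-adjoint $R_c^*$. We write $\dot a,\dot b$ for the derivatives of $a,b$ with respect to $\rho$ in the direction $f$, and set
\[
Tf=\dot a+\Lambda^{-1}\dot b .
\]
The two summands are the even and the odd part of $Tf$. Hence it suffices to invert $T$ on $C^\infty(S)$.

\begin{proposition}[linearization]\label{prop_lin}
We have $T=\sum_{j=1}^lP_jR_{c_j}$, where each $P_j$ is one of the fixed operators $1$, $\Lambda^{-1}$, $\Lambda^{-1}X_i$, and the amplitudes $c_j$ are tame in $(g,\rho)$. At $(g_\euc,0)$,
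\begin{equation}\label{eq_round}
\dot a(v)=\int_{S\cap v^\perp}f,\qquad \dot b(v)=\av_{S\cap v^\perp}\langle\nabla f,v\rangle .
\end{equation}
The corresponding operator $T_0$ commutes with $G$, and is an isomorphism $H^s\to H^{s+m}$ for every $s$.
\end{proposition}

\begin{proof}
The variation of $\gamma$ is $\mathcal L_Z\gamma$, where $Z=(d\psi_\rho)^{-1}\dot\psi$. The field $Z$ vanishes near $0$, and near $S$ it equals $f(\hat z)z/(1+\rho(\hat z))$, where $\hat z=z/|z|$.

\emph{The area.} By \eqref{eq_first} and \eqref{eq_sys}, the variation $\dot u$ contributes $\int_{\partial D}(\lambda\cdot y)\dot u=0$ to $\dot a$. Since $\Sigma_v$ is minimal,
\[
\dot a(v)=\int_{\Sigma_v}\operatorname{div}_{\Sigma_v}Z=\int_{\Gamma_v}\frac{\gamma(x,\eta)}{1+\rho}\,f ,
\]
where $\eta$ is the outward unit conormal and the integrals use $\gamma$. This is an integral of $f$ over $\Gamma_v$ against a tame weight.

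\emph{The offset.} Let $L=(L_1,L_2,L_3)$ be the linearization of \eqref{eq_sys} in $(u,\lambda)$. In the coordinates $(y,t)$, let $\zeta=d(t-u)(Z)$ along the graph of $u$, and let $j=\dot u+\zeta$. The varied disks in $K_{\rho+sf}$ are minimal for the fixed metric $g$. Their preimages under $\psi_\rho$ are therefore $\gamma$-minimal. Over compact subsets of the open disk, these preimages are graphs of $u+sj+O(s^2)$. Hence $L_1j=0$. Differentiating the other two equations in \eqref{eq_sys}, we get
\begin{equation}\label{eq_j}
L(j,\dot\lambda)=\Big(0,\ L_2(\zeta,0)-\partial_\gamma\Theta(\mathcal L_Z\gamma),\ \int_{\partial D}\zeta\,y\Big).
\end{equation}
Moreover, $\dot b(v)=j(0)$, because $Z$ vanishes near $0$. The right hand side of \eqref{eq_j} involves only $f$ and $\nabla f$ along $\Gamma_v$, with tame coefficients.

Consider the functional $\ell_Q$ that sends $h\in C^{1,\alpha}(\partial D)$ to the value at $0$ of the first component of $L(Q)^{-1}(0,h,0)$. By (T2), $\ell$ is a tame element of $C^\infty(G;H^{-n-2}(\partial D))$. It is equivariant: $\ell_{QO}=\ell_Q\circ O$ for $O\in O(n)$. So rotational derivatives in $y$ are derivatives in $Q$. By (T3), $\ell$ is a smooth function on $G\times\partial D$ that depends tamely on $(g,\rho)$. The third component of \eqref{eq_j} enters $j(0)$ through a vector in $\R^n$, which is tame by (T2). Thus $\dot b(v)$ is an integral over $\Gamma_v$ of $f$ and $X_if$ against tame weights.

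All these weights are functions of $(y,v)$ with $y\in S\cap v^\perp$. We extend them to $S\times S$ using $\pi$ and $\chi$, as in \eqref{eq_Phi}. This gives
\[
\dot a=R_cf,\qquad \dot b=R_{c'}f+\sum_iR_{c_i'}X_if .
\]

It remains to move the derivatives to the left. Let $Y_i$ denote $X_i$ acting in the variable $v$, and let $\mu_i=\chi(x\cdot v)Y_i\Phi/|\nabla_v\Phi|^2$. Then $\delta'(\Phi)=\sum_i\mu_iY_i\delta(\Phi)$. For a rotation field $X$ in the variable $x$, put $d_i=c\,\mu_iX\Phi$. Integration by parts gives
\[
R_cXf=-R_{Xc}f-\sum_iX_iR_{d_i}f+\sum_iR_{Y_id_i}f .
\]
So $T$ has the asserted form.

\emph{The round ball.} Here $\zeta=0$, and \eqref{eq_j} says that $j$ is harmonic with
\[
\partial_rj-j+\langle\nabla f,v\rangle=\dot\lambda\cdot y\quad\text{on }\partial D.
\]
Averaging over $\partial D$ gives \eqref{eq_round}. Let $p_k$ be the Gegenbauer polynomial of $S^n$ with $p_k(1)=1$. On spherical harmonics of degree $k$, the Funk--Hecke formula gives $\dot a=|S^{n-1}|\,p_k(0)f$ and $\dot b=p_k'(0)f$. Now
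\[
|p_{2i}(0)|=\frac{1\cdot3\cdots(2i-1)}{n(n+2)\cdots(n+2i-2)},\qquad |p_{2i+1}'(0)|=(2i+1)\,|p_{2i}(0)|,
\]
and $p_{2i+1}(0)=p_{2i}'(0)=0$. Hence the eigenvalue of $T_0$ in degree $k$ is nonzero, with modulus comparable to $(1+k)^{-m}$.
\end{proof}

\subsection{Conclusion of the argument}
The following theorem is proved in Section \ref{sec_inv}, independently of the geometric problem.

\begin{theorem}[inversion]\label{thm_inv}
Let $T=\sum_jP_jR_{c_j}$, with $P_j$ as in Proposition \ref{prop_lin}, and with $\Phi\in C^\infty(S\times S)$ odd in $v$. Suppose that for $(\Phi,c)=(\Phi_0,c^0)$ the operator $T$ commutes with $G$ and is an isomorphism $L^2\to H^m$. Then for all $(\Phi,c)$ near $(\Phi_0,c^0)$ the operator $T$ is bijective on $C^\infty(S)$, and $(\Phi,c,h)\mapsto T^{-1}h$ is tame.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm_main} (classification)]
The map $(g,\rho)\mapsto(g,a,b)$ is tame, and its derivative is triangular. By Proposition \ref{prop_lin} (linearization) and Theorem \ref{thm_inv} (inversion), the derivative is bijective near $(g_\euc,0)$, with a tame family of inverses. The Nash--Moser theorem gives (2).

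The first assertion of (1) is Lemma \ref{lem_crit} (critical points). If $a$ is constant, the domain is therefore Zoll. Conversely, a Zoll family yields a continuous injective map from $\RP^n$ to the critical set of $a$ in $\RP^n$. By invariance of domain this map is onto $\RP^n$, so $a$ is constant.

For the last assertion, consider the map $(x,v)\mapsto(x,\nabla_x\Phi/|\nabla_x\Phi|)$ from $\{\Phi=0\}$ to the unit tangent bundle of $S$. When $\{\Phi=0\}$ is parametrized by $(y,v)$, this map is $C^1$-close to the identity. Hence it is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_bodies} (convex bodies)]
Let $\rho_t$ be the function with $a=|D|$ and $b=t\dot b$, where $\dot b$ is given by \eqref{eq_round}. Since $f$ is odd, $\dot a=0$, and so $\rho_t=tf+O(t^2)$. If $K_{\rho_t}$ is a ball, its radius is $1$ and its center $z_t$ is $O(t)$, so $\rho_t=z_t\cdot x+O(t^2)$. If this happens for a sequence $t\to0$, then $f$ is linear.

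If $K_\rho=-K_\rho$, uniqueness in Proposition \ref{prop_red} gives $\Sigma_v=-\Sigma_v$. So in both of the remaining cases $b=0$. A ball centered at $0$ has the same data $(a,b)$, and therefore equals $K_\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_three} (three-balls)]
We use the compactness theorem of Fraser--Li \cite{FL}, for varying metrics as in \cite{MNS}. Suppose metrics with $\Ric\geq0$ on $B^3$ converge smoothly to $g_\euc$. Then any embedded free boundary minimal disks for these metrics subconverge, smoothly and with multiplicity one, to such a disk in the round ball. The limit is equatorial by Theorem \ref{thm_nitsche}. Hence, for small deformations, all embedded free boundary minimal disks are almost equatorial, and the first assertion follows.

For the second, take $g=g_\euc$, $a=\pi+t\varphi$ and $b=0$, with $t\neq0$ small. There is a function on $\RP^2$ with three critical points. One can add any finite number of birth-death critical points to it in disjoint flow boxes.
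\end{proof}

\subsection{The Gauss lemma}
For a $k$-plane $E\subset T_pM$ with orthonormal basis $e_i$, let $\Sc(E)$ be the sum of the sectional curvatures of $e_i\wedge e_j$ over ordered pairs $i\neq j$. Let $g_r$ be the pullback of $r^{-2}g$ under $z\mapsto\exp_p(rz)$. It depends smoothly on $r$, including at $r=0$, and
\[
g_r=g_\euc-\tfrac13r^2\,\mathrm{Rm}(\cdot,z,\cdot,z)+O(r^3).
\]
Consequently,
\begin{equation}\label{eq_area}
|B\cap E|_{g_r}=|B^k|\Big(1-\frac{r^2\,\Sc(E)}{6(k+2)}\Big)+O(r^3).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_gauss} (Gauss lemma)]
Let $\rho_r$ be the function given by Theorem \ref{thm_main} (classification) for the data $(g_r,|D|,0)$. The asserted uniqueness is part of that theorem. The function $\rho_r$ is smooth in $r$, and $\rho_r=r^2f+O(r^3)$ for some $f$. Hence the domains are strictly convex. Also, $r(1+\rho_r)$ has positive $r$-derivative, so their boundaries foliate a punctured neighborhood of $p$.

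All the disks have area $|D|r^n$ and pass through $p$, since $a=|D|$ and $b=0$. The normal of $\Sigma_v$ at $p$ is proportional to $v-\nabla_yU(0,v)$. This defines a self-map of $\RP^n$ that is $C^1$-close to the identity, so every hyperplane occurs.

The quadratic term of $g_r$ is invariant under $z\mapsto-z$, so it does not contribute to $b$ at order $r^2$. By \eqref{eq_round} and \eqref{eq_area}, $f$ is the even function with
\[
n\av_{S\cap v^\perp}f=\frac{\Sc(p)-2\Ric_p(v,v)}{6(n+2)} .
\]
The average of $\Ric_p(x,x)$ over $S\cap v^\perp$ is $(\Sc(p)-\Ric_p(v,v))/n$. This gives \eqref{eq_exp}.
\end{proof}

\begin{proposition}[intermediate dimensions]\label{prop_weyl}
Let $2\leq k\leq n-1$. Suppose that $r_i\to0$ and $\rho_i\to0$ smoothly, and that $(K_{\rho_i},g_{r_i})$ carries a continuous family of free boundary minimal $k$-disks through $0$ of area $|B^k|$, indexed by the $k$-planes $E$. Suppose these converge smoothly to $B\cap E$, uniformly in $E$. Then the Weyl tensor $W$ vanishes at $p$.
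\end{proposition}

\begin{proof}
Consider \eqref{eq_sys} for maps $u:B^k\to\R^{n+1-k}$. Its linearization at the flat disk consists of $n+1-k$ copies of $L_0$. The usual implicit function theorem gives a disk $\Sigma_E$, with area $a(E)$ and offset $b(E)\in E^\perp$. These are $C^2$ functions of $(g,\rho)\in C^8\times C^8$, uniformly in $E$.

Fix $E$. The integral $\int u\otimes y$, computed over $E$, has a nondegenerate zero on the family of flat disks. So for large $i$, uniformly in $E$, it also vanishes on some member of the given family, and that member is $\Sigma_E$. Hence $a\equiv|B^k|$ and $b\equiv0$.

We drop the index $i$ and put $\eps=r^2+\|\rho\|_{C^8}$. The computations leading to \eqref{eq_round} and \eqref{eq_area} give
\begin{equation}\label{eq_k}
\begin{aligned}
\int_{S\cap E}\rho&=\frac{|B^k|\,r^2\,\Sc(E)}{6(k+2)}+O(r^3+\eps^2),\\
\av_{S\cap E}(\nabla\rho)^{E^\perp}&=O(r^2+\eps^2).
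\end{aligned}
\end{equation}
Averaging over all $E\subset v^\perp$ yields $\|T_0\rho\|_{L^2}\leq C(r^2+\eps^2)$. By Proposition \ref{prop_lin}, the same bound holds for $\|\rho\|_{H^{-m}}$. With $s=n+9$, interpolation gives
\[
\|\rho\|_{C^8}^2\leq C\|\rho\|_{H^{-m}}\|\rho\|_{H^{2s+m}}=o(r^2+\eps^2).
\]
Thus $\eps^2=o(r^2)$. By \eqref{eq_k}, the function $\Sc(E)$ is a uniform limit of transforms $E\mapsto\int_{S\cap E}f$.

Define $W(E)$ like $\Sc(E)$, with $W$ in place of the curvature tensor. The difference $\Sc(E)-W(E)$ is the trace over $E$ of a symmetric bilinear form, so it is such a transform. On the other hand, the average of $W(E)$ over the planes containing a given vector is a combination of traces of $W$, and hence vanishes. So $W(E)$ is orthogonal to all these transforms, and therefore to itself. Thus $W(E)\equiv0$.

Let $W_{ab}$ be the sectional curvatures of $W$ in an orthonormal basis. Choose distinct indices $a,b,c,d$ and $k-2$ further indices. Adjoin to the latter the pairs $ac$, $bc$, $ad$, $bd$, and take the alternating sum of the four equations $W(E)=0$. This gives $W_{ac}-W_{bc}=W_{ad}-W_{bd}$. Summing over $d\neq a,b$ and using that $W$ is trace-free, we get $W_{ac}=W_{bc}$. So all the $W_{ab}$ are equal, and hence zero.
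\end{proof}

\subsection{Spheres}

\begin{proof}[Proof of Theorem \ref{thm_spheres} (spheres)]
Put $\gamma=e^{2\rho}g$, and consider the hyperspheres $\Gamma(Q,u)=\{QF(y,u(y)):y\in S^{n-1}\}$. The almost equatorial ones are those with $\|u\|_{C^{2,\alpha}}<\eps_0$. Write the first variation of area as $\int_{S^{n-1}}H\phi$, and replace \eqref{eq_sys} by
\[
H-\lambda\cdot y=0,\qquad\int_{S^{n-1}}u\,y=0 .
\]
At the round metric, $H$ linearizes to $-\Delta-(n-1)$, whose kernel consists of the linear functions. So the linearized system is an isomorphism $C^{2,\alpha}\times\R^n\to C^\alpha\times\R^n$. The proofs of Proposition \ref{prop_red} (reduced family) and Lemma \ref{lem_crit} (critical points) now apply without change. They give hyperspheres $\Gamma_v$, of area $a(v)$, which are minimal exactly when $da(v)=0$. Let $b(v)$ be the mean of $u_Q$.

As before, $\dot u$ does not contribute to $\dot a$, so $\dot a=(n-1)\int_{\Gamma_v}f$. Furthermore, $L(\dot u,\dot\lambda)=(-\partial_\rho H(f),0)$, and the right hand side involves only $f$ and $\nabla f$ along $\Gamma_v$. The equivariance argument in Proposition \ref{prop_lin} (linearization) shows that $T$ has the form stated there. At the round metric,
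\[
-\Delta\dot u-(n-1)\dot u+(n-1)\langle\nabla f,v\rangle=\dot\lambda\cdot y .
\]
So \eqref{eq_round} holds, up to the factor $n-1$ in $\dot a$. We conclude by Theorem \ref{thm_inv} (inversion) and the Nash--Moser theorem, as in the proof of Theorem \ref{thm_main}.
\end{proof}

\section{Inversion of perturbed Funk transforms}\label{sec_inv}

Throughout this section, $\Phi\in C^\infty(S\times S)$ is odd in $v$ and close to $\Phi_0=x\cdot v$. Our goal is to prove Theorem \ref{thm_inv} (inversion). We write $\|\cdot\|_s$ for the norm $\|\Lambda^s\cdot\|_{L^2}$ of $H^s(S)$, and put $\mathcal B=\mathcal L(H^{-m},H^m)$ and $\tau_Qh=h\circ Q$.

That products like $RR^*$ are pseudodifferential goes back to Guillemin--Sternberg \cite{GS} and Quinto \cite{Quinto}, and this is the basis of the right inverse in \cite{AMN}. We give a direct argument, which allows arbitrary amplitudes. Regularity is measured by conjugation with rotations, in the spirit of \cite{Beals}.

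\subsection{Products of transforms}
Let $V=\{(v,e)\in S\times S:e\perp v\}$. For $\kappa\in C^\infty(V\times\R/2\pi\mathbb Z)$ we set
\[
I_\kappa h(v)=\int_0^\pi\!\!\int_{S\cap v^\perp}\kappa(v,e,\theta)\,h(\cos\theta\,v+\sin\theta\,e)\sin^{n-2}\theta\,de\,d\theta .
\]

\begin{lemma}[kernel estimate]\label{lem_ker}
There is $l=l(n)$ such that $\|I_\kappa\|_{\mathcal B}\leq C\|\kappa\|_{C^l}$.
\end{lemma}

\begin{proof}
The kernel of $I_\kappa$ is $\kappa/\sin\theta$, which is smooth for $w\neq\pm v$. Using a partition of unity and the antipodal map, we may assume that it is supported near the diagonal in a single chart. Write it there as $K(v,z)$, with $z=w-v$. The quantities $e$ and $\theta/|z|$ are smooth functions of $(v,z/|z|,|z|)$, and the second is positive. Hence, for multi-indices $I$ and $J$,
\[
|\partial_v^I\partial_z^JK|\leq C\|\kappa\|_{C^{|I|+|J|}}\,|z|^{-1-|J|}.
\]
We decompose dyadically in $z$, and integrate by parts $n$ times in each piece. For the Fourier transform in $z$ this gives
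\[
|\partial_v^I\hat K(v,\xi)|\leq C\|\kappa\|_{C^{|I|+n}}\sum_{j\geq0}\frac{2^{-j(n-1)}}{(1+2^{-j}|\xi|)^{n}}\leq\frac{C\|\kappa\|_{C^{|I|+n}}}{(1+|\xi|)^{2m}},
\]
where we used $n\geq2$.

Now expand $K$ in a Fourier series in $v$. The term of frequency $q$ is a Fourier multiplier, followed by multiplication with $e^{iq\cdot v}$ and a cutoff. The multiplier has norm at most $C_N\|\kappa\|_{C^{N+n}}(1+|q|)^{-N}$ from $H^{-m}$ to $H^m$. The multiplication has norm at most $C(1+|q|)^m$ on $H^m$. The series converges for $N>n+m$.
\end{proof}

\begin{proposition}[products]\label{prop_prod}
For any amplitudes $c,c'$ we have $R_cR_{c'}^*\in\mathcal B$, and
\[
(\Phi,c,c')\mapsto\big(Q\mapsto\tau_QR_cR_{c'}^*\tau_Q^{-1}\big)\in C^\infty(G;\mathcal B)
\]
is tame. In particular, $R_cR_{c'}^*$ depends continuously on $(\Phi,c,c')$ in the norm of $\mathcal B$. Moreover, $R_c:L^2\to H^m$ is bounded.
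\end{proposition}

\begin{proof}
By definition,
\[
R_cR_{c'}^*h(v)=\int_S\int_S\delta(\Phi(x,v))\,\delta(\Phi(x,w))\,c(x,v)\,c'(x,w)\,h(w)\,dw\,dx .
\]
The points $w=\pm v$ have measure zero in the hypersurface $\{\Phi(x,\cdot)=0\}$. So we may use the polar coordinates \eqref{eq_Psi}, in which $dw=\sin^{n-1}\theta\,de\,d\theta$. On $\{\Phi(x,v)=0\}$ we have $\delta(\Phi(x,w))=\delta(\Psi)/\sin\theta$. Therefore $R_cR_{c'}^*=I_\kappa$, where
\[
\kappa(v,e,\theta)=\int_S\delta(\Phi(x,v))\,\delta(\Psi(x,v,e,\theta))\,c(x,v)\,c'(x,w)\,dx .
\]
The pair $(\Phi,\Psi)$ is close to $(x\cdot v,x\cdot e)$, so $\kappa$ is tame by (T4). Conjugation by $\tau_Q$ replaces $\kappa$ with $\kappa(Qv,Qe,\theta)$. The first assertions now follow from Lemma \ref{lem_ker} (kernel estimate). Finally,
\[
\|R_c^*h\|_0^2=\langle R_cR_c^*h,h\rangle\leq C\|h\|_{-m}^2,
\]
and the last assertion follows by duality.
\end{proof}

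\subsection{A local estimate}
The transform $R_1$ has a large kernel. On functions supported in a small cap, however, it is uniformly bounded below.

\begin{lemma}[local estimate]\label{lem_loc}
Let $\Omega\subset S$ be a cap of radius $\pi/4$. There is a constant $C$ such that
\[
\|f\|_0\leq C\|R_1f\|_m
\]
for all $\Phi$ near $\Phi_0$ and all $f\in L^2$ supported in $\Omega$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a cutoff that equals $1$ on $\Omega$ and is supported in the concentric cap of radius $\pi/3$. The function
\[
\tilde\Phi(x,v)=x\cdot v+\sigma(x)(\Phi-\Phi_0)(x,v)-\sigma(-x)(\Phi-\Phi_0)(-x,v)
\]
is odd in each variable, is close to $\Phi_0$, and equals $\Phi$ on $\Omega\times S$. Let $\tilde R$ be its transform with amplitude $1$. Both $\tilde R$ and $\tilde R^*$ annihilate odd functions and take values in even functions.

Proposition \ref{prop_prod} (products) applies to $\tilde\Phi(x,v)$, and also to $\tilde\Phi(v,x)$. So $\tilde R\tilde R^*$ and $\tilde R^*\tilde R$ are both close in $\mathcal B$ to the square of the round Funk transform. By the formula for $p_{2i}(0)$, that square is an isomorphism $H^{-m}_{\mathrm{even}}\to H^m_{\mathrm{even}}$. Hence both products are isomorphisms between these spaces, with uniformly bounded inverses.

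The second product shows that $\tilde R:L^2_{\mathrm{even}}\to H^m_{\mathrm{even}}$ is injective. The first provides the uniformly bounded right inverse $\tilde R^*(\tilde R\tilde R^*)^{-1}$. Thus $\tilde R$ has a uniformly bounded inverse. If $f$ is supported in $\Omega$ and $f_+$ is its even part, then $R_1f=\tilde Rf_+$ and $\|f\|_0=\sqrt2\,\|f_+\|_0$. This proves the lemma.
\end{proof}

\subsection{Proof of the inversion theorem}

\begin{proof}[Proof of Theorem \ref{thm_inv} (inversion)]
The operators $P_j$ are bounded on every $H^s$, and their conjugates by $\tau_Q$ depend smoothly on $Q$ in operator norm. Put
\[
M=TT^*=\sum_{i,j}P_iR_{c_i}R_{c_j}^*P_j^* .
\]
By Proposition \ref{prop_prod} (products) and (T2), the map $Q\mapsto\tau_QM\tau_Q^{-1}$ is an element of $C^\infty(G;\mathcal B)$ that depends tamely on $(\Phi,c)$. At $(\Phi_0,c^0)$ it is a constant isomorphism. So for nearby data $M$ is invertible, and
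\[
\tau_QM^{-1}h=(\tau_QM\tau_Q^{-1})^{-1}\tau_Qh .
\]
By (T2) and (T3), $M^{-1}$ preserves $C^\infty(S)$, and $M^{-1}h$ is tame in $(\Phi,c,h)$. Hence $T^*M^{-1}$ is a tame right inverse of $T$. It remains to show that $T$ is injective.

Let $\Pi=1-T^*M^{-1}T$. This is the orthogonal projection of $L^2$ onto $\ker T$. Fix a finite partition of unity $\{\chi_i(x)\}$ subordinate to caps of radius $\pi/4$, and regard each $\chi_i$ as an amplitude. Then
\begin{equation}\label{eq_schur}
(R_{\chi_i}\Pi)(R_{\chi_i}\Pi)^*=R_{\chi_i}R_{\chi_i}^*-(R_{\chi_i}T^*)\,M^{-1}\,(TR_{\chi_i}^*).
\end{equation}
By Proposition \ref{prop_prod}, the right hand side is continuous in $(\Phi,c)$ with respect to the norm of $\mathcal B$. It vanishes at $(\Phi_0,c^0)$, where $\Pi=0$. The $\mathcal B$-norm of the left hand side is the square of the norm of $R_{\chi_i}\Pi:L^2\to H^m$. So for any $\eps>0$, and all data sufficiently close to $(\Phi_0,c^0)$,
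\[
\sum_i\|R_{\chi_i}f\|_m\leq\eps\|f\|_0\qquad\text{for all }f\in\ker T .
\]
Since $R_{\chi_i}f=R_1(\chi_if)$, Lemma \ref{lem_loc} (local estimate) now gives
\[
\|f\|_0\leq\sum_i\|\chi_if\|_0\leq C\eps\|f\|_0\qquad\text{for all }f\in\ker T,
\]
with $C$ independent of $\eps$. Choosing $\eps<1/C$, we conclude that $\ker T=0$. Thus $T^{-1}=T^*M^{-1}$, and the theorem is proved.
\end{proof}

\end{document}
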